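\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\hs}{\hat s}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral disjointness of Pascal adics]{Every system is spectrally disjoint from almost every Pascal adic system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any finite measure on the circle, we prove that the spectral type of the Pascal adic system is singular to it for all Bernoulli parameters outside a set of Hausdorff dimension zero. Thus each Pascal system is spectrally disjoint from almost every other one, and every measure-preserving system is disjoint from almost every Pascal system.
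\end{abstract}

\maketitle

\section{Introduction}

An adic transformation on an isotropic diagram has a continuous family of ergodic measures, so one combinatorial map produces a whole curve of measure-preserving systems. Petersen \cite{Pe} found this curve for the Delannoy diagram, and asked about the spectra of its points and the joinings between them. The same questions were raised in \cite{MP} for the basic member of the class, Vershik's Pascal adic. The Pascal systems are totally ergodic \cite{PS,AP} and loosely Bernoulli \cite{JR}, and their symbolic model is topologically weakly mixing \cite{MP}. Vershik conjectured that their spectrum is continuous; see \cite{V} for the history. We know of no published result that tells their spectral types apart.

Here we show that the spectral types are almost always mutually singular, and in fact almost always singular to any measure chosen in advance. Let $\sigma_p$ denote the maximal spectral type, on the functions of mean zero, of the Pascal system with parameter $p$.

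\begin{thm*}
For every finite Borel measure $\sigma$ on the circle, the set of $p\in(0,1)$ for which $\sigma_p$ is not singular to $\sigma$ has Hausdorff dimension zero.
\end{thm*}

The closest results we know are del Junco's theorem for Baire-generic transformations \cite{dJ} and Chaika's theorem that every transformation is disjoint from almost every interval exchange \cite{Ch}. Both exploit periodic approximation or rigidity, which we do not use. Our argument is nearer to the study of generalized Riesz products in \cite{Bo,DE,KR}.

The proof has two halves. In Sections \ref{sec:arith}--\ref{sec:large} we show that, for most $p$, the measure $\sigma_p$ has very few large Fourier coefficients at most scales. The main difficulty is to exclude long runs of scales at which a frequency imitates an eigenvalue; this needs the arithmetic of binomial coefficients. In Sections \ref{sec:phases} and \ref{sec:disj} we show that such a measure assigns nearly uniform phases to the towers of almost every other Pascal system, and that uniform phases force cancellation.

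We now define the systems. The \emph{Pascal graph} has vertices $v=(a,b)\in\Z_+^2$, of \emph{level} $|v|=a+b$, and edges from $v$ to $v+e_1$ and $v+e_2$. There are $h_v=\binom{a+b}{a}$ paths from the origin to $v$; put $h_v=0$ off $\Z_+^2$. Of the edges entering $v$, the one from $v-e_1$ comes first. Infinite paths $x=(x_0,x_1,\dots)$ that eventually agree are compared at their last differing edges, and $Tx$ is the successor of $x$. For $0<p<1$ and $q=1-p$, the ergodic measure $\mu_p$ makes the steps independent, equal to $e_1$ and $e_2$ with probabilities $p$ and $q$.

We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. Positive constants $c,C$ may change from line to line and may depend on $p$ and on quantities declared to be fixed. We will use vertices whose two coordinates are comparable to their level. For these,
\begin{equation}\label{eq:ratio}
1+c\le h_{v+e_i}/h_v\le C .
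\end{equation}

\section{Towers}\label{sec:towers}

For a finite path $\gamma$, let $s(\gamma)$ be the sum of $h_{w-e_1}$ over its edges of the form $(w-e_2,w)$. This is additive under concatenation. For paths from the origin to $v$ it is the rank in $\{0,\dots,h_v-1\}$, which $T$ raises by one. Distinct paths with the same endpoints have distinct values of $s$. Moving a path across the unit square with lower left corner $w$ changes $s$ by $\pm h_w$.

Let $f$ be a real function of finitely many steps with $|f|\le1$, and let $\sigma_f$ be its spectral measure. Write $\Prob_v,\E_v$ for the uniform law on paths $\gamma$ from the origin to $v$. This is the conditional law under every $\mu_p$. For $|v|$ large put
\[
\varphi_v(\theta)=\E_v\big[f(\gamma)e(\theta s(\gamma))\big].
\]
Given the vertices of a path at some levels, the pieces between them are independent and uniform. Define
\[
D_{t,t'}(\theta)=\prod|\cos\pi\theta h_{x_n}|,
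\]
the product being over those $n=t,t+2,\dots,t'-2$ for which $x_{n+2}=x_n+e_1+e_2$. Conditioning on every second vertex gives, for even $t'-t$,
\begin{equation}\label{eq:damp}
|\varphi_v(\theta)|\le\E_v\big[|\varphi_{x_t}(\theta)|\,D_{t,t'}(\theta)\big]\qquad(t<t'\le|v|).
\end{equation}
The large sieve \cite{MV} says that for any function $F$ of the path and any $\delta$-separated subset $\Theta$ of the circle,
\begin{equation}\label{eq:sieve}
\sum_{\theta\in\Theta}\big|\E_v[F\,e(\theta s)]\big|^2\le\Big(1+\frac1{\delta h_v}\Big)\E_v|F|^2 .
\end{equation}

For $H$ large let $y_H(x)$ be the last vertex of $x$ with $h\le H$. For an arc $I$ of length $1/H$ put $k_I(\theta)=(1+H\operatorname{dist}(\theta,I))^{-2}$.

\begin{lem}\label{lem:tower}
Let $f'$ be $f$ times the indicator of an event that is determined by the path up to $y_H$ and on which $h_{y_H}\ge cH$. Let $\varphi'_y$ be the corresponding transforms. Then
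\[
\sigma_{f'}(I)\le C\sum_y\mu_p\{y_H=y\}\,h_y\int k_I\,|\varphi'_y|^2\,d\theta .
\]
\end{lem}

\begin{proof}
The set $\{y_H=y\}$ is a union of orbit segments of length $h_y$. Take a modulated Dirichlet kernel $P$, with at most $cH$ frequencies, such that $|P|\ge1/2$ on $I$ and $|P|^2\le Ck_I$. Then $\sigma_{f'}(I)\le4\|P(T)f'\|_2^2$. Each value of $P(T)f'$ involves at most two segments on which $f'$ is not identically zero. At the cost of a factor $2$ we may treat the segments separately and apply Parseval's identity.
\end{proof}

\section{Multiples of binomial coefficients}\label{sec:arith}

This section holds for every $p$. We first show that if $\theta h_v$ is near an integer throughout a small box, then those integers are exactly proportional to the $h_v$. The proof begins by applying a polynomial that vanishes at the unimodular solutions of Pascal's recurrence, a device also used in \cite{LSV}.

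\begin{lem}\label{lem:exact}
Let $n=|w|$ be large and $W=(\log n)^4$. Suppose $\|\theta h_v\|\le1/100$ on $w+[-W,W]^2$, and let $K_v$ be the integer nearest to $\theta h_v$. Then $K_v/h_v$ has the same value at $w$, $w+e_1$ and $w+e_2$.
\end{lem}

\begin{proof}
By symmetry it is enough to treat $e_1$. The errors $\delta_v=\theta h_v-K_v$ satisfy Pascal's recurrence in the box. Fix the second coordinate $b$ of $w$ and regard everything as a function of $a$. Let $S$ be the shift $a\mapsto a+1$, and put $Y=2-S-S^{-1}$ and $j=\lceil2\log_2n\rceil$. The recurrence gives $Y\delta(\cdot,b)=-S\delta(\cdot,b-2)$.

(1) We claim that $|(1-Y)^j\delta(\cdot,b)|\le2^{-j}$ within distance $0.6W$ of $w$. Up to sign and shift this function is $Y^j(1-Y)^j\delta'$, where $\delta'=\delta(\cdot,b+2j)$, extended by zero outside the box. Put
\[
A(\phi)=\frac{y^j(1-y)^j}{1+(y/1.1)^{50j}},\qquad y=2-2\cos\phi .
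\]
In a strip $|\operatorname{Im}\phi|\le c/j$ this is analytic and $O(3^{-j})$, as one sees by separating $|y|\le1.2$ from $|y|>1.2$. Its Fourier coefficients are therefore $O(3^{-j}e^{-c|i|/j})$. Our function is their convolution with $\delta'+1.1^{-50j}Y^{50j}\delta'$. The latter is at most $1$ within distance $0.9W$ of $w$, and at most $C^j$ everywhere. This proves the claim.

(2) The operator $L=(a+1)S-(a+b+1)$ annihilates $h$, so $E=LK=-L\delta$ is integer valued. We have
\[
(1-Y)^{j+1}L=L(1-Y)^{j+1}+(j+1)(S-S^{-1})(S-1)(1-Y)^j .
\]
By (1), $(1-Y)^{j+1}E$ has modulus less than $1$, and so vanishes. Hence, within distance $W/2$ of $w$,
\[
E(a)=2\operatorname{Re}(\omega^aP(a)),\qquad\omega=e(1/6),\quad d=\deg P\le j .
\]
On each residue class modulo $6$, $E$ is an integer-valued polynomial. Thus $DP\in\Z[\omega][a]$, where $D=6^{d+1}d!$.

The operator $\omega^{-a}L\omega^a$ raises degrees by one and multiplies leading coefficients by the unit $\omega-1$. Division therefore gives $\omega^aP=L(\omega^aQ)+c_0\omega^a$, where $DQ$ and $Dc_0$ have coefficients in $\Z[\omega]$ of size at most $n^{Cj}$. Put $K'=K-2\operatorname{Re}(\omega^aQ)$, so that $LK'=2\operatorname{Re}(c_0\omega^a)$.

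(3) With $\Delta=S-1$ we have the identity
\[
\Delta^mL=(a+1+m)\Delta^{m+1}+(m-b)\Delta^m .
\]
Let $\varpi$ be a prime with $j<\varpi<W/10$. Choose $0\le m<\varpi$ with $m\equiv b$, and take $a\equiv-1-m\pmod\varpi$. Applying the identity to $DK'$ shows that $\varpi$ divides $2\operatorname{Re}(Dc_0(\omega-1)^m\omega^a)$. The same holds at $a+\varpi$, and $\omega^\varpi=\omega^{\pm1}$, so $\varpi$ divides $Dc_0$. The product of these primes exceeds $e^{cW}>n^{Cj}$. Hence $c_0=0$, and $K'=\rho h$ for a constant $\rho$.

(4) Now $\delta=(\theta-\rho)h-2\operatorname{Re}(\omega^aQ)$. The first term is at most $n^{Cj}$ at the right end of our interval. By \eqref{eq:ratio} it is at most $1/100$ on the left half, so there $|2\operatorname{Re}(\omega^aQ)|\le1/50$. Suppose $Q\ne0$. On some residue class the polynomial $2\operatorname{Re}(\omega^aQ)$ has degree $d-1$ and leading coefficient of modulus at least $1/D$. Taking $d-1$ differences with a step $k\in6\Z$ of size about $W/(10d)$ gives $k^{d-1}\le2^d6^{d+1}d/100$. This fails for $d=1$, and it fails for $d\ge2$ because $k\ge c(\log n)^3$. Thus $Q=0$ and $K=\rho h$.
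\end{proof}

Let $z$ have large level $n$, and let $B\le n^{0.9}$ be large. Call $\theta$ \emph{$(z,B)$-structured} if there is a rational $\rho$ such that
\[
\rho h_w\in\Z\quad\text{and}\quad|\theta-\rho|h_w\le1/4
\]
at every vertex $w$ of the rectangle with corners $z+\frac12B(p,q)$ and $z+\frac34B(p,q)$.

\begin{lem}\label{lem:gap}
If $\theta$ and $\theta'$ are $(z,B)$-structured, then either $\|\theta-\theta'\|\le1/h_z$ or $\|\theta-\theta'\|\ge n^{cB}/h_z$.
\end{lem}

\begin{proof}
The rectangle contains a square $(a,b)+[0,R)^2$ with $R\ge cB$. Let $g$ be the greatest common divisor of the heights on it. The classical Hankel determinant of the factorials gives
\[
\det\big[h_{(a+i,b+j)}\big]_{0\le i,j<R}=\prod_{i<R}\frac{i!\,(a+b+i)!}{(a+i)!\,(b+i)!}\le h_{(a,b)}^R\Big(\frac{CR}n\Big)^{R(R-1)/2}.
\]
This is a positive multiple of $g^R$, so $g\le h_zn^{-cB}$. Finally, $\rho-\rho'\in g^{-1}\Z$.
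\end{proof}

\begin{lem}\label{lem:loss}
Fix $\kappa>0$. Let $n=|z|$ be large, let $B\in[n^\kappa,n^{0.9}]$ be even, and let $u$ be a vertex of level $n$ within distance $B^{0.8}$ of $z$. If $\theta$ is not $(z,B)$-structured, then under $\mu_p$
\[
\E\big[D_{n,n+B}(\theta)\mid x_n=u\big]\le1-c .
\]
\end{lem}

\begin{proof}
Let $\eps>0$ be small in terms of $p$ and $\kappa$. A \emph{defect} is a vertex $w$ with $|w|\equiv n\pmod2$ and $\|\theta h_w\|>\eps$. If $\|\theta h_w\|>2\eps$, then one of $w,w-e_1,w-e_2$ is a defect. It suffices to show that the walk from $u$ visits a defect within $B-2$ steps with probability at least $c$. Let $\mathbf L$ be its mean line $t\mapsto u+t(p,q)$.

(1) Put $W=(\log2n)^4$. Call $y$ \emph{exposed} if the box of radius $2W$ about $y+\lfloor W^2(p,q)\rfloor$ contains a defect. By the local limit theorem, the walk from such a $y$ visits that defect within $2W^2$ steps with probability at least $c/W$. So, by the Markov property, we are done if with probability at least $1/2$ the walk meets $W^4$ exposed vertices at times in $[B/5,B/3]$.

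Otherwise some path that stays within $B^{0.6}$ of $\mathbf L$ has, in this time range, a stretch of length $B^{0.9}$ without exposed vertices. Translate the stretch by $\lfloor W^2(p,q)\rfloor$ and apply Lemma \ref{lem:exact} along it. We get a rational $\rho$ and a path from $y$ to $y'$ on which $\rho h\in\Z$ and $|\theta-\rho|h\le1/100$.

If $\rho h$ is integral at two of $w,w-e_1,w-e_2$, it is integral at the third. Hence it is integral on the rectangle with corners $y,y'$. Write $y=(a_0,b_0)$. Let $a^*,b^*\le\infty$ be maximal such that $\rho h$ is integral on $[a_0,a^*]\times\{b_0\}$ and on $\{a_0\}\times[b_0,b^*]$. Then it is integral on $\cR=[a_0,a^*]\times[b_0,b^*]$.

Start on $\mathbf L$ midway between $y$ and $y'$. This point is at distance at least $cB^{0.9}$ from the sides of $\cR$, and $|\theta-\rho|h$ is exponentially small there. Follow $\mathbf L$, rounded to the lattice, to the first point $z'$ that either has $|\theta-\rho|h\ge1$ or is within $\sqrt B$ of the top or right side of $\cR$. This happens before time $0.9B$, since otherwise $\theta$ would be $(z,B)$-structured.

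(2) Suppose $z'$ is not within $\sqrt B$ of those sides. For a small constant $c'$, the walk stays within $c'\sqrt B$ of $\mathbf L$ with probability at least $c$. Such a walk is still in $\cR$ when $|\theta-\rho|h$ passes $1/2$. By \eqref{eq:ratio} it visits a vertex of the right parity in $\cR$ with $c\le|\theta-\rho|h\le1/2$. This is a defect.

(3) Suppose $z'$ is within $\sqrt B$ of the right side; the top is symmetric. For $b_0\le b\le b^*$ put $\psi_i(b)=\rho h_{(a^*+i,b)}$ modulo $1$. Then $\psi_0=0$ and $\psi_i(b)-\psi_i(b-1)=\psi_{i-1}(b)$. So $\psi_1$ is a constant $c_0$, nonzero by maximality of $a^*$, and $\psi_J$ is a polynomial whose $(J-1)$st difference is $c_0$. Since
\[
(a^*+1)h_{(a^*+1,b)}=(a^*+b+1)h_{(a^*,b)},
\]
we have $\|c_0\|\ge1/(2n)$.

Let $J=\lceil4/\kappa\rceil+1$. Let $b$ range over an interval of length $\sqrt B$ lying $C\sqrt B$ below $z'$. For $C$ large, $|\theta-\rho|h=o(1)$ in these rows and the columns $a^*+1,\dots,a^*+J$. Weyl's inequality, in the form of \cite[Proposition 4.3]{GT}, gives $Q=Q(J)$ such that either $\|\psi_J\|\ge1/10$ on a tenth of the interval, or
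\[
\|kc_0\|\le QB^{-(J-1)/2}\le Qn^{-2}\quad\text{for some }1\le k\le Q .
\]
The second alternative forces $\|c_0\|\ge1/(2Q)$. In either case, if $\eps$ is small, one column contains $c\sqrt B$ defects within $C\sqrt B$ of $\mathbf L$. The walk enters this column at any given one of them with probability at least $c/\sqrt B$, and these events are disjoint.
\end{proof}

\begin{prop}\label{prop:wm}
If $\int f\,d\mu_p=0$, then $\varphi_v(\theta)\to0$ uniformly in $\theta$ as $|v|\to\infty$ with $v/|v|\to(p,q)$.
\end{prop}

\begin{proof}
Under $\mu_p$, the continuous functions $\E|\varphi_{x_n}(\theta)|$ decrease in $n$. We show that they tend to zero pointwise. For $\theta=0$ this follows from ergodicity.

Let $\theta\notin\Z$. For even $n$ let $z_n$ be a vertex of level $n$ nearest to $n(p,q)$, and let $B_n=2\lfloor n^{0.8}\rfloor$. Suppose $\theta$ is $(z_n,B_n)$-structured for all large even $n$. Consecutive rectangles overlap, so they share one $\rho$, and $\theta=\rho$. A prime $\varpi$ dividing the denominator of $\rho$ then divides some height on every large level. This is impossible on the levels $\varpi^r-1$, which are the blocking sets of \cite{PS,Pe}. So there are infinitely many disjoint blocks to which Lemma \ref{lem:loss} applies, and \eqref{eq:damp} gives $\E|\varphi_{x_n}(\theta)|\to0$.

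By Dini's theorem the convergence is uniform. It remains to note that $|\varphi_v|\le\E_v|\varphi_{x_n}|$, and that for fixed $n$ the law of $x_n$ under $\Prob_v$ tends to its law under $\mu_p$.
\end{proof}

\section{Splitting of spectral measures}\label{sec:split}

Let $I_n(\theta)$ be the dyadic arc of \emph{generation} $n$, that is, of length $2^{-n}$, containing $\theta$. For a finite measure $\sigma$, call $n$ \emph{$R$-heavy} at $\theta$ if $\sigma(I_{n+R}(\theta))>\frac12\sigma(I_n(\theta))$. We say that $\sigma$ \emph{splits} if
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\sigma\{\theta:n\text{ is $R$-heavy at }\theta\}=0 .
\]
We will prove this for the Pascal spectral measures, outside a small set of parameters. That set comes from the Erd\H os--Kahane argument \cite{Er,Ka}, which was brought into spectral theory by Bufetov and Solomyak \cite{BS}.

Put $H_p(a,b)=p^{-a}q^{-b}$. An \emph{$\ell$-path} is a sequence $z_0=0,z_1,\dots$ of vertices on one path, with $|z_i|=i\ell$. Call $p$ \emph{$\ell$-regular} if, for all large $M$, all $\tau\in[1,e^{\ell^2}]$ and all $\ell$-paths, more than $M/\ell$ of the indices $0\le i<M$ satisfy
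\begin{equation}\label{eq:EK}
\max\big(\|\tau H_p(z_i)\|,\|\tau H_p(z_i+e_1)\|\big)>e^{-\ell^2}.
\end{equation}
Let $\cE$ be the Borel set of $p$ that are $\ell$-regular for only finitely many even $\ell$.

\begin{lem}\label{lem:EK}
The set $\cE$ has Hausdorff dimension zero.
\end{lem}

\begin{proof}
Restrict $p$ to a compact interval and let $\ell$ be large. Suppose the condition fails for $M$. There are at most $(2\ell+2)^M$ choices for the $\ell$-path and for the set of indices satisfying \eqref{eq:EK}.

The pair $(\tau H_p(z_i),\tau H_p(z_i+e_1))$ has ratio $p$. The next pair is a homogeneous function of it, with Lipschitz constant at most $C^\ell$. So the nearest integer pair at $i$ leaves at most $C^\ell$ possibilities for the one at $i+1$, and only one if neither index satisfies \eqref{eq:EK}. Altogether there are at most $e^{C\ell^2}(C\ell)^M$ sequences of integer pairs. Each determines $p$ to within $Ce^{-c\ell(M-1)}$. Thus the $p$ that are not $\ell$-regular form a set of dimension at most $C(\log\ell)/\ell$. The lemma follows by letting $\ell\to\infty$ and taking countable unions.
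\end{proof}

\begin{prop}\label{prop:peaks}
Let $p\notin\cE$, $\int f\,d\mu_p=0$ and $\eps>0$. If $R$ is large enough, the following holds for all large $N$. For every $v=(a,b)$ of level $N$ with $|a-pN|\le\sqrt{N\log N}$, and every $2^R/h_v$-separated set $\Theta$,
\[
\sum_{\theta\in\Theta}|\varphi_v(\theta)|^2\le\eps .
\]
\end{prop}

\begin{proof}
Fix a large even $\ell$ for which $p$ is $\ell$-regular, then a small $c_1>0$, then a small $\kappa>0$. Put
\[
M_0=\lfloor c_1R\rfloor,\quad L=\lfloor c_1\log N\rfloor,\quad\Lambda=\lceil N^\kappa\rceil,\quad t_0=N-\Lambda\ell .
\]
Let $z(t)$ be a vertex of level $t$ nearest to the segment from $0$ to $v$, and put $d(t)=\min(t,N-t)$. A path is \emph{straight at $t$} if $|x_t-z(t)|\le d(t)^{0.55}$. By Hoeffding's inequality for sampling without replacement, this fails with $\Prob_v$-probability at most $2e^{-cd(t)^{0.1}}$.

(1) \emph{The top levels.} Write $v_i=x_{N-i\ell}$. Block $i$ is the piece of path from $v_i$ to $v_{i-1}$. It is \emph{degenerate} if it has fewer than two steps $e_1$ or no step $e_2$. It is \emph{noisy} for $\theta$ if
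\[
\max(\|\theta h_{v_i}\|,\|\theta h_{v_i+e_1}\|)>e^{-\ell^2}/3 .
\]
If a block is noisy and not degenerate, the average of $e(\theta s)$ over the paths with its endpoints has modulus at most $1-c$.

For $M_0\le M\le\Lambda$, window $M$ consists of the blocks $i$ with $M-\min(M,L)<i\le M$. A path is \emph{regular} if it is straight at $t_0$ and the proportion of degenerate blocks in each window is at most $1/(10\ell)$. Since $\ell$ is large, the irregular paths have probability at most $Ce^{-cM_0}+C\Lambda e^{-cL}+o(1)$. By \eqref{eq:sieve} their contribution to $\varphi_v$ is small in $\ell^2(\Theta)$.

Say that $\theta$ is \emph{alive at $M$} if the proportion of noisy blocks is at most $1/(3\ell)$ in each window up to $M$. We claim that
\begin{equation}\label{eq:alive}
\|\theta-\theta'\|\ge1/h_{v_M}\quad\text{for distinct }\theta,\theta'\in\Theta\text{ alive at }M .
\end{equation}
Put $\delta=\|\theta-\theta'\|$. We have $\delta h_{v_{M_0}}\ge1$. If \eqref{eq:alive} fails, then $\tau=\delta h_{v_{M'}}$ lies in $[1,e^{\ell^2}]$ for some $M'\in[M_0,M)$. For $|z|\le\ell L+1$,
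\[
\delta h_{v_{M'}+z}=\tau H_p(z)+O(C^{\ell L}N^{-1/3}),
\]
and the error is $o(1)$ because $c_1$ is small. So, along window $M'$, \eqref{eq:EK} can hold only at blocks that are noisy for $\theta$ or for $\theta'$. These make up a proportion at most $2/(3\ell)$, contradicting $\ell$-regularity.

Consider the contribution to $\varphi_v(\theta)$ of the regular paths on which $\theta$ first fails to be alive at $M$. Condition on $v_0,\dots,v_M$. The averages over these blocks contribute a factor of modulus at most $e^{-c\min(M,L)}$. What remains is the transform at $v_M$ of a function that is bounded by $1$ and does not depend on $\theta$. The relevant frequencies are $c/h_{v_M}$-separated, by \eqref{eq:alive} or, for $M=M_0$, by hypothesis. Jensen's inequality and \eqref{eq:sieve} bound the $\ell^2(\Theta)$ norm of this contribution by $Ce^{-c\min(M,L)}$. The sum over $M$ is at most $Ce^{-cM_0}+C\Lambda e^{-cL}$, which is small for large $R$ and $N$ if $\kappa$ is small.

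It remains to bound the contribution $\varphi^*(\theta)$ of the regular paths on which $\theta$ is alive at $\Lambda$. We call such a $\theta$ a \emph{survivor} of the path.

(2) \emph{Separation at lower levels.} Fix a large $n_1$. From now on all levels considered are congruent to $N$ modulo $\ell$. For $n_1\le t\le t_0$ write $d=d(t)$, and note that $d\ge t^\kappa$. Divide $[t+d^{0.75},t+d^{0.8}]$, up to a remainder, into consecutive intervals $[n,n+B]$ with $B\sim C_1(n-t)/\log t$, where $C_1$ is a large constant. There are at least $c\log^2t$ of them, and each has $B\ge d^{0.7}$.

Call $\theta$ \emph{certified at $t$} if it is $(z(n),B)$-structured for more than half of these intervals. Two frequencies certified at $t$ are structured for a common interval. By Lemma \ref{lem:gap}, \eqref{eq:ratio} and the choice of $C_1$, they satisfy
\begin{equation}\label{eq:cert}
\|\theta-\theta'\|\,h_{z(t)}\notin\big[2^{-d^{0.7}},2^{d^{0.7}}\big].
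\end{equation}
Let $\Theta_t$ consist of the $\theta\in\Theta$ for which $t$ is the highest level without certification, and let $\Theta_\infty$ consist of those certified at every level. These sets do not depend on the path.

Start from \eqref{eq:alive} at $M=\Lambda$ and apply \eqref{eq:cert} at successive levels downward. We find that the survivors in $\Theta_t$ of a regular path that is straight at $t$ are $1/h_{x_t}$-separated. We also find that a regular path has at most $C(n_1)$ survivors in $\Theta_\infty$. Conditioning on $v_0,\dots,v_\Lambda$ and using Proposition \ref{prop:wm} at $v_\Lambda$, we get
\[
\sum_{\Theta_\infty}|\varphi^*|^2\longrightarrow0\qquad(N\to\infty).
\]

(3) \emph{Uncertified frequencies.} Discard the paths that fail to be straight at some level with $d\ge n_1$. Their probability is small if $n_1$ is large. So is their contribution in $\ell^2(\Theta)$, by \eqref{eq:alive} and \eqref{eq:sieve} at $v_\Lambda$. Let $\varphi^{**}$ be what remains of $\varphi^*$.

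Let $\theta\in\Theta_t$. Write $D$ for the factor $D_{n,n'}(\theta)$ spanning the intervals attached to $t$, multiplied by the indicator of straightness at their initial levels. Condition on every second vertex from level $t$ upward. As in \eqref{eq:damp}, $|\varphi^{**}(\theta)|$ is at most $\E_v[\mathbf 1_\theta D|\tilde\varphi_{x_t}(\theta)|]$. Here $\mathbf 1_\theta$ indicates that the upper path is retained and has $\theta$ as a survivor, and $\tilde\varphi$ is the transform of a function bounded by $1$ that does not depend on $\theta$. Cauchy--Schwarz, the separation in (2), and \eqref{eq:sieve} give
\[
\sum_{\Theta_t}|\varphi^{**}|^2\le2\sup_{\theta\in\Theta_t}\E_vD .
\]
On the first $2t$ steps, the density of $\Prob_v$ with respect to $\mu_p$ is at most $Ct^C$. Indeed it is always at most $1/\mu_p\{x_N=v\}\le N^C$, and for $t\le N^{1/3}$ it is bounded, by comparing the probabilities of single steps. Lemma \ref{lem:loss} applies on at least half of the intervals attached to $t$. Hence
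\[
\E_vD\le Ct^Ce^{-c\log^2t}.
\]
The sum over $t\ge n_1$ is small if $n_1$ is large.
\end{proof}

\begin{thm}\label{thm:split}
If $p\notin\cE$ and $\int f\,d\mu_p=0$, then $\sigma_f$ splits.
\end{thm}

\begin{proof}
Each arc of generation $n$ contains at most one arc of generation $n+R$ with more than half of its mass. So the set where $n$ is $R$-heavy consists of two families of such arcs, each with $2^{-n}$-separated centers.

Put $H=2^{n+R}$, and let $f'$ be $f$ restricted to the event that $y_H$ satisfies the hypothesis of Proposition \ref{prop:peaks}. By the law of the iterated logarithm, $\|f-f'\|_2\to0$ as $n\to\infty$. Also $\sigma_f\le2\sigma_{f'}+2\sigma_{f-f'}$. Sum Lemma \ref{lem:tower} over either family. The result is at most a constant times an average of sums $\sum_{\theta\in\Theta}|\varphi_y(\theta)|^2$, where $\Theta$ is a translate of the set of centers. Proposition \ref{prop:peaks} applies to these sums.
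\end{proof}

\section{Large Fourier coefficients}\label{sec:large}

Non-concentrated measures have few large Fourier coefficients; see Khalil \cite{Kh}. We need a finite version, which we deduce in the usual way from the following case of Shmerkin's inverse theorem \cite[Theorem 2.1]{Sh}.

\emph{Given $\eps>0$ and $D_0$, there are $D\ge D_0$ and $\eps'>0$ such that the following holds for all large multiples $m$ of $D$. Let $\mu,\nu$ be probability measures on $2^{-m}\Z/\Z$ with $\|\mu*\nu\|_2\ge2^{-\eps'm}\|\mu\|_2$. After translating $\mu$ and $\nu$, there are sets $A\subset\operatorname{supp}\mu$ and $B\subset\operatorname{supp}\nu$ with these properties.
\begin{itemize}
\item $\|\mu|_A\|_2\ge2^{-\eps m}\|\mu\|_2$, and $\mu$ is constant on $A$ up to a factor $2$.
\item $\nu(B)\ge2^{-\eps m}$.
\item For each $0\le s<m/D$, either every dyadic arc of generation $sD$ that meets $A$ has at least $2^{(1-\eps)D}$ subarcs of generation $(s+1)D$ meeting $A$, or every one that meets $B$ has just one such subarc meeting $B$.
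\end{itemize}}

Fix $\eta\in(0,1/10)$ and $R$. For an arc $I$ of generation $n$ with $\sigma(I)>0$, and an integer $g$, let $G(I)$ be the set of $\theta\in I$ at which at most $\eta g$ of the generations $n,\dots,n+g-R$ are $R$-heavy. Let $\cL(I)$ be the set of integers $k$ with $|k|\le2^{g/2}$ such that
\[
\Big|\int_{G(I)}e(2^n\xi\theta)\,d\sigma(\theta)\Big|\ge2^{-\sqrt g}\sigma(I)\quad\text{for some }\xi\in[k,k+1].
\]

\begin{lem}\label{lem:sparse}
If $g$ is large in terms of $\eta$ and $R$, then $|\cL(I)|\le2^{6\eta g}$ for all $\sigma$ and $I$.
\end{lem}

\begin{proof}
We may assume $\sigma(G(I))\ge2^{-\sqrt g}\sigma(I)$. Take $\eps=\eta/(4R)$, $D_0=6R$ and $m=D\lfloor g/D\rfloor$. Rescale $I$ to $[0,1)$, and let $\nu$ be the normalized discretization of $\sigma|_{G(I)}$ at scale $2^{-m}$.

Suppose $\|\mu*\nu\|_2\ge2^{-\eps'm}\|\mu\|_2$. Let $S$ be the set of $s$ at which $B$ does not branch. For $s\in S$, each arc of generation $sD$ in the untranslated grid has at most four subarcs of generation $(s+1)D$ meeting $B$. At a point of $G(I)$, the conditional $\sigma$-masses over the ranges $[sD,(s+1)D]$, $s\in S$, have product at most $2^{-(|S|(D-R)-\eta g)/R}$. To see this, use in each range the residue class modulo $R$ with the most non-heavy generations. Summing over the tree of $B$ gives
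\[
2^{-\eps m-\sqrt g}\le4^{|S|}\,2^{-(|S|(D-R)-\eta g)/R},
\]
so $|S|D\le3\eta m$. Therefore $|A|\ge2^{(1-\eps)(1-3\eta)m}$, and $\|\mu\|_2^2\le2^{-(1-5\eta)m}$.

Applying this to the convolution powers of $\nu$, we obtain $\|\nu^{*j}\|_2^2\le2^{-(1-5\eta)m}$ for $j=\lceil1/\eps'\rceil+1$. The convolution power on the line has no larger norm. By Parseval's identity,
\[
\int_{|\xi|\le2^{m-1}}|\hat\nu(\xi)|^{2j}\,d\xi\le2^{5\eta m}.
\]
Since $\hat\nu$ is $2\pi$-Lipschitz, each element of $\cL(I)$ accounts for at least $2^{-C\sqrt g}$ of this integral.
\end{proof}

\section{Random phases}\label{sec:phases}

Let $\mathbf A=\Z[\zeta,\zeta^{-1}]$ and $\beta=1+\zeta^{-1}$. The elements $\beta^{a+b}\zeta^b$ satisfy Pascal's recurrence in $(a,b)$. For a path $\gamma$ from the origin, let $\hs(\gamma)$ be the sum of $\beta^{a+b}\zeta^{b+1}$ over the vertices $(a,b)$ from which it takes a step $e_2$. If $\iota_y$ is the additive map with $\iota_y(\zeta^i)=h_{y+(-i,i)}$, then the translated path $y+\gamma$ satisfies
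\begin{equation}\label{eq:iota}
s(y+\gamma)=\iota_y(\hs(\gamma)).
\end{equation}
Write $\pi(\gamma)$ for the $\mu_p$-probability of $\gamma$, and $\pi(z)$ for that of visiting $z$. In this section all estimates are uniform for $p$ in a compact interval.

Two different paths of length $t$ have different values of $\hs$ modulo $\beta^t$, as one sees at their first disagreement. Call a pair $(\gamma,\gamma')$ of such paths \emph{$k$-linked} if
\[
\hs(\gamma')-\hs(\gamma)+\zeta^k\in\beta^t\mathbf A .
\]
Call it \emph{exact} if this element is zero and the paths have the same endpoint. Given $k$, the first $i$ steps of either member of a linked pair determine those of the other. Since $\zeta^k\equiv(-1)^k(1+k\beta)$ modulo $\beta^2$, we must have $|k|\le3$ when $t\ge2$.

\begin{lem}\label{lem:linked}
There is a set of paths of length $t$, with probability tending to zero as $t\to\infty$, that contains a member of every inexact linked pair.
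\end{lem}

\begin{proof}
Let $b_i,b_i'$ be the second coordinates at time $i$. Put into the set all paths with $|b_i-qi|>t^{0.6}$ for some $i$, and consider an inexact pair of remaining paths. For $i\ge t/2$,
\[
Q_i=\beta^{-i}\big(\hs(\gamma'|_i)-\hs(\gamma|_i)+\zeta^k\big)
\]
belongs to $\mathbf A$. The orders of its terms at $\zeta=0$ and $\zeta=\infty$ show that its exponents lie in $(\min(b_i,b_i'),\max(b_i,b_i')]$. If $b_i=b_i'$, then $Q_i=0$, the paths agree afterward, and the pair is exact. So the paths do not meet at any time $i\ge t/2$.

Put $\Delta=\lceil2t^{0.6}\rceil$ and $i=t-\Delta$. Specify $k$, the first half of $\gamma$, the numbers $b_i,b_i'$, and the last $\Delta$ steps of both paths. These data determine $Q_i$ modulo $\beta^\Delta$, and hence $Q_i$ itself. We claim that they determine $\gamma$. Two pairs with the same data satisfy
\[
\hs(\gamma_1|_i)-\hs(\gamma_2|_i)=\hs(\gamma_1'|_i)-\hs(\gamma_2'|_i).
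\]
The left side is a signed sum of $\beta^{a+b}\zeta^b$ over the squares between $\gamma_1$ and $\gamma_2$. If these paths differ and their last loop closes at $(a,b)$, then the sum has degree $b-1$ and lowest exponent $1-a$. The same applies to the right side. So $\gamma_1$ and $\gamma_1'$ both pass through $(a,b)$ after time $t/2$, a contradiction.

The paths $\gamma$ in question thus have total probability at most $Ct^24^\Delta\max(p,q)^{t/2}$, which tends to zero.
\end{proof}

For $\omega$ in the compact dual group of $\mathbf A$, with Haar measure $d\omega$, put
\[
P_z(\omega)=h_z^{-1/2}\sum_{\gamma:0\to z}\omega(\hs(\gamma)).
\]
This has $L^2$ norm one. We show that its $L^1$ norm is much smaller when $z$ is a likely endpoint. The argument resembles the overlap estimate for directed polymers \cite{CSY}, although the phases here are not independent.

\begin{lem}\label{lem:L1}
There is $t$ such that, for all large multiples $r$ of $t$ and all $z$ of level $r$,
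\[
\pi(z)^{1/2}\int|P_z|\,d\omega\le\exp(-r^{1/6}).
\]
\end{lem}

\begin{proof}
The left side is the $L^1$ norm of $\sum_{\gamma:0\to z}\pi(\gamma)^{1/2}\omega(\hs(\gamma))$. By orthogonality, the paths with $|b_n-qn|>r^{0.6}$ at some multiple $n$ of $t$ contribute at most $Cr\exp(-r^{0.2})$. The sum over the others is $F_0(0)$, where $F_r$ is the indicator of the second coordinate of $z$, and the vectors $F_n\in\ell^2(\Z)$ are obtained by applying
\[
(KF_{n+t})(b)=\sum_{|\gamma|=t}\pi(\gamma)^{1/2}\,\omega\big(\beta^n\zeta^b\hs(\gamma)\big)F_{n+t}(b+b_t(\gamma))
\]
and restricting, at each stage, to $|b-qn|\le r^{0.6}$.

Condition on the values of $\omega$ on $\beta^{n+t}\mathbf A$. They determine $F=F_{n+t}$, which we normalize to have norm one. The variable $Z=\|KF\|^2$ is at most $2^t$ and has conditional mean $1$. Let $Z_j$ be the conditional mean of $Z\,\omega(\beta^n\zeta^j)$. Expanding the square, $Z_j$ is a sum over $b$ and over $(j-b)$-linked pairs.

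Exact pairs give nonnegative terms. Those of the form $(e_1e_2\gamma'',e_2e_1\gamma'')$ alone contribute $pq$ to $\sum_jZ_j$. By Cauchy--Schwarz, the inexact pairs contribute at most $14$ times the square root of the probability in Lemma \ref{lem:linked}. So for a fixed large $t$ we have $\sum_j|Z_j|\ge pq/2$.

Only $O(r^{0.6})$ of the $Z_j$ are nonzero, and the $\zeta^j$ are distinct and nonzero modulo $\beta^t$. Bessel's inequality shows that the conditional variance of $Z$ is at least $cr^{-0.6}$. Hence the conditional mean of $\sqrt Z$ is at most $1-cr^{-0.6}$. Iterating gives $\int\|F_0\|\,d\omega\le\exp(-cr^{0.4})$.
\end{proof}

\section{Spectral disjointness}\label{sec:disj}

\begin{prop}\label{prop:main}
Let $\sigma$ be a probability measure that splits. Let $\lambda$ be a probability measure on a compact subset of $(0,1)$, with $\lambda(J)\le C|J|^\alpha$ for all intervals $J$ and some $\alpha\in(0,1]$. Then $\sigma\perp\sigma_p$ for $\lambda$-almost every $p$.
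\end{prop}

\begin{proof}
It suffices to treat $\sigma_f$, where $f$ is the indicator of a cylinder. Fix $0<\eta<\alpha/100$. Choose $R$ so that every large generation is $R$-heavy with $\sigma$-probability at most $\eta^2$. Let $r$ be large, as in Lemma \ref{lem:L1}, and put $g=r^7$. Constants $C$ below do not depend on $r$. We evaluate elements of $\mathbf A$ at $\zeta=p/q$.

(1) \emph{Choice of parameters and frequencies.} Let $\mathcal X$ be the set of nonzero $Q\in\mathbf A$ with exponents in $[-r,r]$ and coefficients of modulus at most $e^{5r}$. It has at most $e^{Cr^2}$ elements. For $|z|=r$, the function $|P_z|$ depends on $2r+1$ circle variables and has Lipschitz constant at most $e^{2r}$. By Jackson's theorem it is within $e^{-r}$ of a linear combination of the characters in $\mathcal X\cup\{0\}$, with coefficients of modulus at most $2^r$.

Consider the rational functions
\[
\Phi=\beta^{4r}\zeta^b\,\tilde Q/Q,\qquad Q,\tilde Q\in\mathcal X,\quad0\le b\le4r .
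\]
Each vanishes at $\zeta=-1$, so none is constant. Call $p$ \emph{good} if $|Q|\ge e^{-r^4}$ and $|\Phi'|\ge e^{-r^4}$ at $p/q$ for all these $Q$ and $\Phi$. Otherwise $p/q$ is within $e^{-cr^3}$ of a root of one of $e^{Cr^2}$ nonzero integer polynomials of degree at most $Cr$. For large $r$, the good $p$ thus have $\lambda$-measure at least $1-\eta$.

Say that an arc $I$ is \emph{matched} with $p$ if
\[
|\Phi(p/q)-k'/k|\le2^{-g/6}
\]
for some $\Phi$ and some $k,k'\in\cL(I)$ with $k\ne0$. By Lemma \ref{lem:sparse}, the good $p$ matched with a given $I$ are covered by $2^{12\eta g}e^{Cr^2}$ intervals of length $2^{-g/7}$. They have $\lambda$-measure at most $\eta$.

Let $J\to\infty$ with $r$ fixed. Call $j\in[J,2J)$ \emph{useful} for $(\theta,p)$ if $I=I_{jg}(\theta)$ is not matched with $p$ and $\theta\in G(I)$. Let $\Omega=\Omega_J(p)$ be the set of $\theta$ for which at least half of the $j$ are useful. It is a union of arcs of length $1/H$, where $H=2^{2Jg}$. Markov's inequality gives
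\begin{equation}\label{eq:Omega}
\int_{p\text{ good}}\sigma(\Omega_J(p)^c)\,d\lambda(p)\le6\eta
\end{equation}
for large $J$. We will show that for each good $p$, summing over those arcs,
\begin{equation}\label{eq:aff}
\sum_{I\subset\Omega}\big(\sigma(I)\sigma_f(I)\big)^{1/2}\longrightarrow0 .
\end{equation}

(2) \emph{Decomposition of paths.} For $J\le j<2J$ let $y_j$ be the first vertex of the path with $h\ge2^{jg+g/4}$. The \emph{record} $Y$ of the path lists $y_H$, each $y_j$, and the vertices $r$, $4r$ and $5r$ steps after each $y_j$. Each $j$ has two \emph{segments}: the first $r$ steps after $y_j$, and the $r$ steps beginning $4r$ steps after $y_j$.

Retain the records all of whose vertices $v=(a,b)$ satisfy $|a-p|v||\le|v|^{2/3}$. Their total probability tends to one, and there are at most $J^Cg^{CJ}$ of them. Let $f'$ be the corresponding restriction of $f$. It is enough to prove \eqref{eq:aff} for $f'$.

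Let $\Gamma_Y$ be the set of paths to $y_H$ with record $Y$. Put
\[
A_Y(\theta)=|\Gamma_Y|^{-1/2}\sum_{\gamma\in\Gamma_Y}f(\gamma)e(\theta s(\gamma)),\qquad\pi(Y)=\sum_{\gamma\in\Gamma_Y}\pi(\gamma).
\]
Lemma \ref{lem:tower} gives
\begin{equation}\label{eq:records}
\sigma_{f'}(I)^{1/2}\le C\sum_Y\pi(Y)^{1/2}\Big(\int k_I|A_Y|^2\Big)^{1/2}.
\end{equation}
The path is free on each segment. By \eqref{eq:iota}, a segment from $y$ to $y+z$ therefore contributes to $A_Y$ the factor $P_z(\omega)$, where $\omega(Q)=e(\theta\iota_y(Q))$. Also $\pi(Y)$ is at most the product of the $\pi(z)$ over the segments.

As $J\to\infty$ we have $\iota_y(Q)/h_y\to Q(p/q)$, uniformly over retained records. So for $Q\in\mathcal X$ the numbers $\xi=2^{-jg}\iota_y(Q)$ attached to either segment satisfy $2^{g/5}\le|\xi|\le2^{g/3}$. The ratio of a number $\xi'$ from the second segment to a number $\xi$ from the first is $\Phi(p/q)+o(1)$ for some $\Phi$. If $\lfloor\xi\rfloor$ and $\lfloor\xi'\rfloor$ both lie in $\cL(I)$, then $I$ is matched.

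Thus, for an unmatched arc $I$ of generation $jg$, we can choose one of the two segments so that none of its numbers $\lfloor\xi\rfloor$ lies in $\cL(I)$. Write $M_j(\theta)$ for its factor and $z_j$ for its displacement. Since $e^{Cr^2}2^{-\sqrt g}\le e^{-r}$, the approximation in (1) yields
\begin{equation}\label{eq:cond}
\int_{G(I)}\big(|M_j|+e^{-r}\big)\,d\sigma\le\sigma(I)\,m_j,\qquad m_j=\int|P_{z_j}|\,d\omega+4e^{-r}.
\end{equation}

(3) \emph{Cancellation.} Fix $Y$. Divide $\Omega$ into at most $3^J$ parts, according to the set of useful $j$ and the segment chosen for each. On one part $\Omega'$ put
\[
V=\prod_{j\text{ useful}}(|M_j|+e^{-r}),
\]
and choose a point $\theta_I$ in each arc $I\subset\Omega'$ of length $1/H$. The $j$th factor changes by at most a factor $2$ over distances up to $2^{-(j+1)g}$. Applying \eqref{eq:cond} from the largest $j$ downward gives
\begin{equation}\label{eq:first}
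\sum_{I\subset\Omega'}\sigma(I)V(\theta_I)\le C^J\prod_{j\text{ useful}}m_j .
\end{equation}
Over any distance a factor changes by at most $e^{2r}$. Since $r\ll g$, it follows that
\[
V(\theta)\le C^J\big(1+H\operatorname{dist}(\theta,I)\big)^{1/2}V(\theta_I).
\]

We now use the device of Klemes and Reinhold \cite{KR}. Write $A_Y=A'\prod_{j\text{ useful}}M_j$. Up to a monomial, $A'$ is the normalized sum over the paths of $\Gamma_Y$ that follow fixed routes on the chosen segments. Distinct paths have distinct ranks, so $\|A'\|_2\le1$ and $\|A_Y\|_2\le1$. Hence
\begin{equation}\label{eq:second}
\sum_{I\subset\Omega'}\frac1{V(\theta_I)}\int k_I|A_Y|^2\le C^J\int\frac{|A_Y|^2}V\le C^J\int|A'|\,|A_Y|\le C^J .
\end{equation}

Combine \eqref{eq:first} and \eqref{eq:second} by Cauchy--Schwarz and insert the result in \eqref{eq:records}. By Lemma \ref{lem:L1}, each useful $j$ contributes at most
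\[
\big(\pi(z_j)m_j\big)^{1/2}\le\big(5\exp(-r^{1/6})\big)^{1/2}.
\]
The sum in \eqref{eq:aff}, for $f'$, is therefore at most
\[
J^C(Cg^C)^J\exp(-Jr^{1/6}/4).
\]
As $g=r^7$, this tends to zero if $r$ is large.

(4) Let $\psi_p$ be the density, with respect to $\sigma$, of the absolutely continuous part of $\sigma_f$. It is a limit of dyadic ratios, so it may be taken jointly Borel in $p$ and $\theta$. By \eqref{eq:aff}, $\int_\Omega\psi_p^{1/2}d\sigma\to0$ for good $p$. Hence $\sigma\{\psi_p>0\}\le\liminf_J\sigma(\Omega_J(p)^c)$. Fatou's lemma and \eqref{eq:Omega} give
\[
\int\sigma\{\psi_p>0\}\,d\lambda(p)\le7\eta .
\]
Let $\eta\to0$.
\end{proof}

\begin{thm}\label{thm:main}
For every finite Borel measure $\sigma$ on the circle, the set of $p$ for which $\sigma_p$ is not singular to $\sigma$ has Hausdorff dimension zero.
\end{thm}

\begin{proof}
Represent $\sigma_p$ as a fixed positive combination of the spectral measures of the centered indicators of cylinders. Let $A_p$ be the set on which its density with respect to $\sigma$ is positive, chosen jointly Borel as above.

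Suppose that $\{p:\sigma(A_p)>0\}$ has positive dimension. By Lemma \ref{lem:EK} and Frostman's lemma, it carries a measure $\lambda$ as in Proposition \ref{prop:main} with $\lambda(\cE)=0$. For $p\notin\cE$, Theorem \ref{thm:split} and Proposition \ref{prop:main} give $\sigma_p\perp\sigma_{p'}$, and hence $\sigma(A_p\cap A_{p'})=0$, for $\lambda$-almost every $p'$. By Fubini's theorem,
\[
\int\lambda\{p:\theta\in A_p\}^2\,d\sigma(\theta)=0 .
\]
So $\sigma(A_p)=0$ for $\lambda$-almost every $p$, a contradiction.
\end{proof}

\begin{cor}
Each of the following holds for all $p$ outside a set of Hausdorff dimension zero.
\begin{enumerate}
\item For any prescribed $p_0\in(0,1)$, the types $\sigma_p$ and $\sigma_{p_0}$ are mutually singular.
\item Any prescribed automorphism of a standard probability space is spectrally disjoint from $(T,\mu_p)$, and the product measure is their only joining.
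\item The type $\sigma_p$ is singular to Lebesgue measure.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $\sigma_{p_0}$, to the maximal spectral type of the automorphism, and to Lebesgue measure. Spectral disjointness implies disjointness \cite{HP}.
\end{proof}

\section{Remarks}

(1) Some exceptional set is necessary. Exchanging the coordinates carries $(T,\mu_p)$ to $(T^{-1},\mu_{1-p})$, so $\sigma_p=\sigma_{1-p}$. We have not proved that this is the only coincidence, or that the exceptional set in Theorem \ref{thm:main} is always countable.

(2) Proposition \ref{prop:wm} implies weak mixing for every $p$. Indeed, let $F$ be an eigenfunction of modulus one with eigenvalue $e(\theta)$. Then $F(x)e(-\theta s(x|_n))$ depends only on $x_n$ and the later steps. So $|\int fF\,d\mu_p|\le\E|\varphi_{x_n}(\theta)|\to0$ for every centered cylinder function $f$, and $F$ is constant.

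(3) The measure $\sigma$ in Theorem \ref{thm:main} need not be a spectral type. For example, given $p_1,\dots,p_k$, almost every $\sigma_p$ is singular to all translates, by rational numbers, of the convolutions of $\sigma_{p_1},\dots,\sigma_{p_k}$.

(4) The Delannoy system of \cite{Pe} is not covered here, and we do not address spectral multiplicity. Sections \ref{sec:arith} and \ref{sec:phases} are the ones that use special features of Pascal's triangle: the first-order recurrence for the heights, and the filtration of $\mathbf A$ by powers of $\beta$. An extension to other isotropic diagrams would need substitutes for both.

\begin{thebibliography}{99}

\bibitem{AP} T. Adams and K. Petersen, \emph{Binomial-coefficient multiples of irrationals}, Monatsh. Math. 125 (1998).

\bibitem{Bo} J. Bourgain, \emph{On the spectral type of Ornstein's class one transformations}, Israel J. Math. 84 (1993).

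\bibitem{BS} A. Bufetov and B. Solomyak, \emph{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. 260 (2014).

\bibitem{Ch} J. Chaika, \emph{Every ergodic transformation is disjoint from almost every interval exchange transformation}, Ann. of Math. 175 (2012).

\bibitem{CSY} F. Comets, T. Shiga and N. Yoshida, \emph{Directed polymers in a random environment: path localization and strong disorder}, Bernoulli 9 (2003).

\bibitem{dJ} A. del Junco, \emph{Disjointness of measure-preserving transformations, minimal self-joinings and category}, Ergodic Theory and Dynamical Systems I, Progr. Math. 10, Birkh\"auser, 1981.

\bibitem{DE} A. Dooley and S. Eigen, \emph{A family of generalized Riesz products}, Canad. J. Math. 48 (1996).

\bibitem{Er} P. Erd\H os, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).

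\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{HP} F. Hahn and W. Parry, \emph{Some characteristic properties of dynamical systems with quasi-discrete spectra}, Math. Systems Theory 2 (1968).

\bibitem{JR} \'E. Janvresse and T. de la Rue, \emph{The Pascal adic transformation is loosely Bernoulli}, Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004).

\bibitem{Ka} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France 25 (1971).

\bibitem{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.

\bibitem{KR} I. Klemes and K. Reinhold, \emph{Rank one transformations with singular spectral type}, Israel J. Math. 98 (1997).

\bibitem{LSV} D. Lind, K. Schmidt and E. Verbitskiy, \emph{Homoclinic points, atoral polynomials, and periodic points of algebraic $\Z^d$-actions}, Ergodic Theory Dynam. Systems 33 (2013).

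\bibitem{MP} X. M\'ela and K. Petersen, \emph{Dynamical properties of the Pascal adic transformation}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem{MV} H. Montgomery and R. Vaughan, \emph{The large sieve}, Mathematika 20 (1973).

\bibitem{Pe} K. Petersen, \emph{An adic dynamical system related to the Delannoy numbers}, arXiv:1105.5505.

\bibitem{PS} K. Petersen and K. Schmidt, \emph{Symmetric Gibbs measures}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem{V} A. Vershik, \emph{Asymptotic theory of path spaces of graded graphs and its applications}, arXiv:1604.03022.

\end{thebibliography}

\end{document}
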